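\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{egs}{Examples}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Bir{\mathsf{Bir}}
\def\Aut{\mathsf{Aut}}
\def\GL{\mathsf{GL}}
\def\Nef{\mathcal{N}}
\def\G{\mathsf{G}}
\def\N{\mathsf{N}}
\def\H{\mathsf{H}}

\numberwithin{equation}{section}

\begin{document}

\title{On the nilpotency class of groups of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the nilpotency class of zero entropy groups of automorphisms of a compact K\"ahler manifold $X$ of dimension $n$. Modulo $\Aut^0(X)$, such a group is virtually nilpotent of class at most $n-1$, as conjectured by Dinh, Lin, Oguiso and Zhang. This follows from an alternative for finitely generated groups of birational transformations: either the degrees grow exponentially, or the $p$-th degree of a word of length $R$ is $O(R^{2p(n-p)})$. Both bounds are optimal.
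\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$, let $\G$ be a group of automorphisms of $X$ whose elements all have zero topological entropy, and set $\G_0=\G\cap\Aut^0(X)$. In \cite{DLOZ1} \textsc{Dinh}, \textsc{Lin}, \textsc{Oguiso} and \textsc{Zhang} prove that {\it $\G/\G_0$ has a nilpotent subgroup of finite index whose derived length is at most $n-1$}. They conjecture that {\it $n-1$ also bounds the nilpotency class} (\emph{see} also \cite[Conjecture 1.2]{DLOZ2}, where the case of tori is treated). We prove this conjecture by a distortion argument, modelled on the one that \textsc{D\'eserti} \cite{De} applies to nilpotent subgroups of the plane \textsc{Cremona} group.

We write $\kappa(X)$ for the \textsc{Kodaira} dimension, and $\gamma_1\N=\N$, $\gamma_{k+1}\N=[\N,\gamma_k\N]$ for the lower central series of a group $\N$.

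\begin{thm}\label{class}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq1$ and $\G$ a subgroup of $\Aut(X)$ of zero entropy. Then $\G/\G_0$ has a subgroup of finite index which is nilpotent of class at most
$$n-\max(1,\kappa(X)).$$
\end{thm}

\noindent In particular, the bounds on the virtual nilpotency class of $\G$ itself which are derived from the conjecture in \cite{DLOZ2} hold unconditionally. The proof also applies in positive characteristic and to pseudo-automorphisms (Theorem \ref{unip}).

The idea of \cite{De} is that the powers of a commutator are short words, so that their degrees must grow slowly. It is used there to show that a dynamical degree equals $1$. We use it on the polynomial scale. If $h$ lies in the $k$-th term of the lower central series, then $h^m$ has length $O(m^{1/k})$, while its degree is at least of order $m^2$. To bound $k$ we therefore need a sharp estimate for the degree of an \emph{arbitrary word} in terms of its length. Such an estimate holds in great generality. Below, $\deg_p$ is the $p$-th degree and $|g|$ is the word length.

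\begin{thm}\label{growth}
Let $X$ be a compact K\"ahler manifold, or a normal projective variety over an algebraically closed field, of dimension $n$. A finitely generated subgroup $\Gamma$ of $\Bir(X)$ has exactly one of the following properties:
\begin{itemize}
\item there are $c>0$ and $\rho>1$ such that $\max_{|g|\leq R}\deg_1(g)\geq c\rho^R$ for all integers $R\geq 1$;
\item there is $C>0$ such that $\deg_p(g)\leq C|g|^{2p(n-p)}$ for all $g\neq\mathsf{id}$ in $\Gamma$ and all $0\leq p\leq n$.
\end{itemize}
\end{thm}

\begin{cor}\label{nilp}
Let $\N$ be a nilpotent subgroup of $\Bir(X)$ generated by finitely many elements of first dynamical degree $1$. Then $\N$ has the second property of Theorem \ref{growth}, and every $h$ in $\gamma_k\N$ satisfies
$$\deg_p(h^m)=O\big(m^{2p(n-p)/k}\big).$$
\end{cor}

\noindent The iterates of a single map have been studied before: \emph{see} \cite{DF} for surfaces, \cite{DLOZ1} for the bound $O(m^{2(n-1)})$ for an automorphism of zero entropy, and the recent work of \textsc{Hu} \cite{Hu} for rational and meromorphic maps. We claim nothing new for cyclic groups. A bound for the iterates of $h$ alone does not involve $k$, and what is new in Theorem \ref{growth} is that it covers all words at once. Its analogue for matrices is due to \textsc{Bell} \cite{Be}. The derived length of nilpotent and polycyclic groups of automorphisms or birational maps is bounded in \cite{Ab, Go, Pol}; such bounds do not control the class.

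\section{A few reminders}

From now on $X$ is as in Theorem \ref{growth}. We assume $n\geq2$, the case of curves being immediate. In the K\"ahler case, birational means bimeromorphic.

\subsection{On nef classes}
A \textsf{model} of $X$ is a compact K\"ahler manifold (resp. a normal projective variety) with a birational morphism to $X$. Any two models are dominated by a third. Let $\Nef$ be the union of the nef cones of all models, each class being identified with its pull-backs. It is a convex cone, and the product of $n$ of its elements is a non-negative real number. The group $\Bir(X)$ acts on $\Nef$ by pull-back and preserves these numbers.

A class $A\in\Nef$ is \textsf{big} if $A^n>0$. We write $A\preceq B$ if
$$A\cdot C_1\cdots C_{n-1}\leq B\cdot C_1\cdots C_{n-1}\qquad\text{for all }C_1,\ldots,C_{n-1}\in\Nef.$$
This relation is transitive, is preserved by $\Bir(X)$, and can be applied to each factor of a product of nef classes. We need three known facts.

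\begin{thm}\label{facts}
Let $A$, $B$, $C$, $C_1,\ldots,C_{n-2}$ belong to $\Nef$.
\begin{itemize}
\item[{\sl (i)}] {\rm(\textsc{Hodge} index theorem; \cite{DN} in the K\"ahler case.)} On the span of finitely many classes, the form $(x,y)\mapsto x\cdot y\cdot C_1\cdots C_{n-2}$ has at most one positive eigenvalue.
\item[{\sl (ii)}] {\rm(\textsc{Siu}'s inequality; \cite[Theorem 2.2.15]{La}, \cite{Da}, \cite{Po}.)} If $A$ is big, then
$$B\preceq n\,\frac{B\cdot A^{n-1}}{A^n}\,A.$$
\item[{\sl (iii)}] {\rm(\cite{LX}, \cite{JL}.)} For $0\leq p\leq n$,
$$(A^n)(B^p\cdot C^{n-p})\leq\binom np(B^p\cdot A^{n-p})(A^p\cdot C^{n-p}).$$
\end{itemize}
\end{thm}

\subsection{Degrees and distortion}\label{degrees}
Fix a big class $\omega$, for instance a K\"ahler or ample class on $X$. For $g$ in $\Bir(X)$ set
$$\deg_p(g)=(g^*\omega)^p\cdot\omega^{n-p},\qquad \|g\|=\inf\{t>0\ |\ g^*\omega\preceq t\omega\}.$$
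We have $\|g\|\geq1$ and $\|gh\|\leq\|g\|\,\|h\|$, and \textsc{Siu}'s inequality gives
\begin{equation}\label{norm}
\deg_1(g)\leq\|g\|\,\omega^n\leq n\deg_1(g).
\end{equation}
It also shows that another choice of $\omega$ changes the degrees by a bounded factor. The \textsf{first dynamical degree} of $g$ is $\lambda(g)=\lim\|g^m\|^{1/m}$. Since $\deg_1(g^{-1})=\deg_{n-1}(g)\leq\|g\|^{n-1}\omega^n$, the equality $\lambda(g)=1$ implies $\lambda(g^{-1})=1$.

\begin{defi}
A finitely generated subgroup $\Gamma$ of $\Bir(X)$ has \textsf{subexponential degree growth} if $e^{-\varepsilon|g|}\|g\|$ is bounded on $\Gamma$ for every $\varepsilon>0$.
\end{defi}

This depends neither on $\omega$ nor on the generating set. The sequence $\max_{|g|\leq R}\|g\|$ is submultiplicative. So, by \textsc{Fekete}'s lemma, $\Gamma$ has subexponential degree growth if and only if the first property of Theorem \ref{growth} fails.

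\begin{lem}[\cite{Ba}, \cite{Gu}]\label{dist}
Let $\N$ be a finitely generated nilpotent group of class $c$.
\begin{itemize}
\item[{\sl (i)}] If $h$ belongs to $\gamma_k\N$, then $|h^m|=O(m^{1/k})$.
\item[{\sl (ii)}] There are $x_1,\ldots,x_l$, each a generator or an element of $\gamma_2\N$, such that every $g$ in $\N$ can be written $x_1^{m_1}\cdots x_l^{m_l}$ with $|m_j|=O(|g|^c)$.
\end{itemize}
\end{lem}

\subsection{Linear actions on classes}\label{linear}
Let $V(X)$ be $\H^{1,1}(X,\R)$ in the K\"ahler case, and the space of real \textsc{Cartier} divisors modulo numerical equivalence in the projective case. Take $\omega$ K\"ahler or ample on $X$. The pseudo-effective cone of $V(X)$ is closed and convex, and contains $\omega$ in its interior. Its section $\{\alpha\cdot\omega^{n-1}=1\}$ is a compact base.

Let $\G$ be a group of automorphisms of $X$ or, if $X$ is projective and $\mathbb{Q}$-factorial, of pseudo-automorphisms. Then $\G$ acts linearly on $V(X)$ and preserves this cone. If $g^*_V$ is the operator induced by $g$, then $\deg_1(g)=(g_V^*\omega)\cdot\omega^{n-1}$. Because $\omega$ is interior to an invariant cone with compact base, \emph{$\deg_1(g)$ is comparable to the operator norm of $g^*_V$}, uniformly in $g$.

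\begin{lem}\label{quad}
If $h\in\G$ acts on $V(X)$ as a unipotent operator other than the identity, then $m\mapsto\deg_1(h^m)$ is a polynomial of degree at least $2$.
\end{lem}

\begin{proof}
This function is a polynomial which is positive on $\Z$, so its degree is even. It is not constant, because the powers of a non-trivial unipotent operator are unbounded.
\end{proof}

\section{Almost invariant classes and relative degrees}

In this section and the next, $\Gamma$ is a subgroup of $\Bir(X)$ with a finite symmetric generating set $S$, and $\omega$ is any big class. We fix $K_0\geq1$ such that
$$s^*\omega\preceq K_0\,\omega\qquad\text{for all }s\in S.$$

\begin{defi}
Let $K,R\geq1$. A class $F\in\Nef$ is \textsf{$(K,R)$-invariant} if $g^*F\preceq KF$ whenever $|g|\leq R$. As $S$ is symmetric, we then have $K^{-1}F\preceq g^*F$ as well.

Let $\Lambda$ be a product, possibly empty, of $n-r$ classes of $\Nef$, with $r\geq1$ and $\Lambda\cdot\omega^r>0$. The \textsf{degree relative to $\Lambda$} is
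$$\delta_\Lambda(R)=\max_{|g|\leq R}\ \frac{\Lambda\cdot g^*\omega\cdot\omega^{r-1}}{\Lambda\cdot\omega^r}\ \geq1.$$
\end{defi}

Cutting by one more almost invariant class lowers the relative degree by a factor of order at most $R^2$. The products $\Lambda$ will play the role of the quasi-nef sequences of \cite{Zh, DLOZ1}.

\begin{pro}\label{step}
Suppose that the $n-r$ factors of $\Lambda$ are $(K,R)$-invariant and that $\Lambda\cdot\omega^r>0$.
\begin{itemize}
\item[{\sl (i)}] If $r=1$, then $\delta_\Lambda(R)\leq K^{n-1}$.
\item[{\sl (ii)}] If $r\geq2$, and $\Theta$ is a $(K,R)$-invariant class with $\Lambda\cdot\Theta\cdot\omega^{r-1}>0$, then
$$\delta_\Lambda(R)\leq n^2(KK_0)^{6n}\,R^2\,\delta_{\Lambda\Theta}(R).$$
\end{itemize}
\end{pro}

The proof rests on \textsc{Ptolemy}'s inequality. The form we need is known in hyperbolic geometry and in the theory of Lorentzian polynomials \cite{BHKL}; we include the short argument.

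\begin{lem}\label{ptolemy}
Let $Q(x,y)=x\cdot y\cdot C_1\cdots C_{n-2}$ with $C_i\in\Nef$. For all $A_1,\ldots,A_4$ in $\Nef$, the numbers $q_{ij}=Q(A_i,A_j)$ satisfy
$$\sqrt{q_{12}q_{34}}\leq\sqrt{q_{13}q_{24}}+\sqrt{q_{14}q_{23}}.$$
\end{lem}

\begin{proof}
Call these three square roots $x$, $y$, $z$. The matrix $(q_{ij})$ has at most one positive eigenvalue. This remains true when its diagonal entries, which are non-negative, are replaced by $0$. The new matrix has trace zero, so it is either singular or of signature $(1,3)$. Its determinant is therefore non-positive. This determinant equals
$$(x+y+z)(x-y-z)(x-y+z)(x+y-z),$$
which would be positive if $x>y+z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
If $r=1$, then $\Lambda\cdot g^*\omega=(g^{-1})^*\Lambda\cdot\omega\leq K^{n-1}\Lambda\cdot\omega$. Assume now that $r\geq2$, and set
$$a=\Lambda\cdot\omega^r,\qquad b=\Lambda\cdot\Theta\cdot\omega^{r-1},\qquad\delta'=\delta_{\Lambda\Theta}(R),\qquad E=(KK_0)^n.$$
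Let $g$ have length $l\leq R$. Choose a path $g_0=\mathsf{id},g_1,\ldots,g_l=g^{-1}$ with $g_{k+1}\in Sg_k$, and put $\omega_k=g_k^*\omega$. Then $|g_k|\leq R$ and
$$K_0^{-1}\omega_k\preceq\omega_{k+1}\preceq K_0\,\omega_k.$$
For a product $P$ of $r-1$ of the classes $\omega_k$ we define
$$\varphi(P)=\frac{\Lambda\cdot\omega\cdot P}{\Lambda\cdot\Theta\cdot P}.$$
The denominator is positive, because $\omega$ is bounded above by a multiple of each $\omega_k$. We go from $\omega_0^{r-1}$ to $\omega_l^{r-1}$ in $(r-1)l$ moves, each of which replaces one factor $\omega_k$ by $\omega_{k+1}$.

\medskip

\noindent{\it 1. One move.} A move replaces $\omega_k\Omega$ by $\omega_{k+1}\Omega$, where $\Omega=\omega_k^j\,\omega_{k+1}^{r-2-j}$ for some $j$. Apply Lemma \ref{ptolemy} to the form $Q(x,y)=x\cdot y\cdot\Lambda\cdot\Omega$ and to the classes $\omega$, $\omega_{k+1}$, $\omega_k$, $\Theta$, in this order. After division by $\sqrt{Q(\Theta,\omega_k)Q(\Theta,\omega_{k+1})}$ we get
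\begin{equation}\label{move}
\sqrt{\varphi(\omega_{k+1}\Omega)}\leq\sqrt{\varphi(\omega_k\Omega)}+\sqrt{\frac{Q(\omega,\Theta)\,Q(\omega_k,\omega_{k+1})}{Q(\Theta,\omega_k)\,Q(\Theta,\omega_{k+1})}}.
\end{equation}
Each of the four numbers in the last term is estimated in the same way. First replace every factor $\omega_{k+1}$ by $\omega_k$, which changes the number by a factor at most $K_0^n$. Then apply $(g_k^{-1})^*$ to the whole product, which does not change it. Finally replace the images of $\Theta$ and of the factors of $\Lambda$ by these classes themselves, which changes it by a factor at most $K^n$. We obtain
$$Q(\omega_k,\omega_{k+1})\leq Ea,\qquad Q(\Theta,\omega_k)\geq b/E,\qquad Q(\Theta,\omega_{k+1})\geq b/E,$$
$$Q(\omega,\Theta)\leq E\ \Lambda\cdot\Theta\cdot(g_k^{-1})^*\omega\cdot\omega^{r-2}\leq Eb\,\delta'.$$
So the last term of \eqref{move} is at most $E^2\sqrt{\delta'a/b}$.

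\medskip

\noindent{\it 2. Summing the moves.} We have $\varphi(\omega_0^{r-1})=a/b$ and $\delta'\geq1$. Hence
$$\sqrt{\varphi(\omega_l^{r-1})}\leq\sqrt{a/b}\,\Big(1+(r-1)R\,E^2\sqrt{\delta'}\Big)\leq nRE^2\sqrt{\delta'a/b}.$$
On the other hand, applying $g^*$ to the numerator and to the denominator of $\varphi(\omega_l^{r-1})$ gives
$$\varphi(\omega_l^{r-1})\geq E^{-2}\,\frac{\Lambda\cdot g^*\omega\cdot\omega^{r-1}}{b}.$$
Therefore $\Lambda\cdot g^*\omega\cdot\omega^{r-1}\leq n^2E^6R^2\delta'a$, as claimed.
\end{proof}

\section{Degree growth in finitely generated groups}

Throughout this section $\Gamma$ has subexponential degree growth. We first construct $(K,R)$-invariant classes with $K$ independent of $R$. Averaging over balls would require a F\o lner condition on $\Gamma$. We maximize a volume instead, combining the idea of \textsc{John}'s ellipsoid with the weights used for extremal norms in \cite{RS}.

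\begin{lem}\label{john}
Let $R\geq1$, and let $\mathcal{C}$ be the convex hull of the classes $e^{-|h|/R}h^*\omega$, $h\in\Gamma$. There is a big class $\Theta$ in $\mathcal{C}$ such that
$$\omega\preceq2^{n+1}\Theta\qquad\text{and}\qquad g^*\Theta\preceq2^{n+1}e^{|g|/R}\,\Theta\quad\text{for all }g\in\Gamma.$$
In particular $\Theta$ is $(K_1,R)$-invariant, where $K_1=2^{n+1}e$.
\end{lem}

\begin{proof}
By the growth assumption, all elements of $\mathcal{C}$ are bounded above by one multiple of $\omega$. So $v=\sup_{A\in\mathcal{C}}A^n$ is finite, and $v\geq\omega^n>0$. Choose $\Theta$ in $\mathcal{C}$ with $\Theta^n\geq v/2$. For $A$ in $\mathcal{C}$, the class $(A+\Theta)/2$ also belongs to $\mathcal{C}$, so
$$n\,A\cdot\Theta^{n-1}\leq(A+\Theta)^n\leq2^nv\leq2^{n+1}\Theta^n.$$
By \textsc{Siu}'s inequality $A\preceq2^{n+1}\Theta$. This applies to $A=\omega$. Moreover
$$g^*\big(e^{-|h|/R}h^*\omega\big)\preceq e^{|g|/R}\,e^{-|hg|/R}(hg)^*\omega\preceq2^{n+1}e^{|g|/R}\,\Theta$$
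for every $h$, and $\Theta$ is a convex combination of the classes $e^{-|h|/R}h^*\omega$.
\end{proof}

\begin{pro}\label{first}
\leavevmode
\begin{itemize}
\item[{\sl (i)}] There is a constant $c$, depending only on $n$ and $K_0$, such that $g^*\omega\preceq c\,|g|^{2(n-1)}\omega$ for all $g\neq\mathsf{id}$.
\item[{\sl (ii)}] If $\Gamma$ fixes a class $M\in\Nef$ with $M^\nu\cdot\omega^{n-\nu}>0$ for some $1\leq\nu\leq n$, then $\deg_1(g)=O(|g|^{2(n-\nu)})$.
\end{itemize}
\end{pro}

\begin{proof}
Let $R=|g|$ and take $\Theta$ from Lemma \ref{john}.

\medskip

\noindent{\sl (i)} All the numbers $\Theta^i\cdot\omega^{n-i}$ are positive. Apply Proposition \ref{step} to $\Lambda=\Theta^i$ for $i=0,\ldots,n-1$ in turn. This gives
$$\frac{g^*\omega\cdot\omega^{n-1}}{\omega^n}\leq\Big(n^2(K_1K_0)^{6n}R^2\Big)^{n-1}K_1^{n-1},$$
and \textsc{Siu}'s inequality concludes.

\medskip

\noindent{\sl (ii)} Since $M$ is bounded above by a multiple of $\omega$, we have $M^j\cdot\omega^{n-j}>0$ for all $j\leq\nu$. For $0\leq j\leq\nu-2$, apply Lemma \ref{ptolemy} to $Q(x,y)=x\cdot y\cdot M^j\cdot\omega^{n-j-2}$ and to the classes $g^*\omega$, $\omega$, $M$, $M$:
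$$Q(g^*\omega,\omega)\,Q(M,M)\leq4\,Q(g^*\omega,M)\,Q(\omega,M).$$
Here $Q(M,M)>0$. Combining these inequalities, we get
$$\deg_1(g)\leq C\ M^{\nu-1}\cdot g^*\omega\cdot\omega^{n-\nu}\leq C'\,\delta_{M^{\nu-1}}(R),$$
with $C$ and $C'$ independent of $g$. Now apply Proposition \ref{step} to $\Lambda=M^{\nu-1}\Theta^i$ for $i=0,\ldots,n-\nu$. The required products are positive because $\omega\preceq2^{n+1}\Theta$. Each of the first $n-\nu$ steps costs a factor $O(R^2)$, and the last one costs a constant.
\end{proof}

This is enough for Theorem \ref{class}. For the higher degrees we use the uniformity of the constant in Proposition \ref{first} {\sl (i)}.

\begin{pro}\label{higher}
For $0\leq p\leq n$ we have $\deg_p(g)=O(|g|^{2p(n-p)})$.
\end{pro}

\begin{proof}
Fix an integer $R\geq1$ and take $\Theta$ from Lemma \ref{john}. Set
$$a_i=\Theta^i\cdot\omega^{n-i},\qquad\mu_i=a_i/a_{i-1}.$$
The letter $C$ denotes constants which do not depend on $R$.

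\medskip

\noindent{\it 1. The class $\Theta$ at larger scales.} Apply Proposition \ref{first} {\sl (i)} with $\Theta$ in place of $\omega$, and with the ball of radius $R$ as generating set. The constant $K_0$ is then replaced by $K_1$, which depends only on $n$. An element of $S$-length at most $T$, where $T\geq R$, has length at most $2T/R$ for the new generators. So $\Theta$ is $(K(T),T)$-invariant for all $T\geq R$, with
$$K(T)=C\,(T/R)^{2n}.$$
We now return to $\omega$ and $S$.

\medskip

\noindent{\it 2. Comparison of the $\mu_i$.} Let $1\leq i\leq n-1$ and $T\geq R$. For $|g|\leq T$ we have $g^*\omega\preceq2^{n+1}K(T)\,\Theta$, so
$$\delta_{\Theta^i}(T)\leq2^{n+1}K(T)\,\mu_{i+1}.$$
By Proposition \ref{step} there is thus an exponent $\beta$, depending only on $n$, such that
$$\delta_{\Theta^{i-1}}(T)\leq C\,(T/R)^{\beta}R^2\mu_{i+1}.$$
In $a_i=\Theta^{i-1}\cdot\Theta\cdot\omega^{n-i}$, write the middle factor as a convex combination of the classes $e^{-|h|/R}h^*\omega$. Taking $T=\max(R,|h|)$ for each term, we find
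$$\mu_i\leq\sup_{T\geq R}\ e^{1-T/R}\,\delta_{\Theta^{i-1}}(T)\leq CR^2\mu_{i+1}.$$

\medskip

\noindent{\it 3. The degrees.} Let $|g|\leq R$. Then
$$(g^*\omega)^p\cdot\Theta^{n-p}=\omega^p\cdot\big((g^{-1})^*\Theta\big)^{n-p}\leq K_1^{n}\,a_{n-p}.$$
Theorem \ref{facts} {\sl (iii)}, applied to $\Theta$, $g^*\omega$ and $\omega$, now gives
$$\deg_p(g)\leq C\,\frac{a_p\,a_{n-p}}{a_n}=C\,\omega^n\prod_{j=1}^p\frac{\mu_j}{\mu_{j+n-p}}\leq CR^{2p(n-p)}.\qedhere$$
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem \ref{growth}]
The two properties exclude each other. If the first one fails, then $\Gamma$ has subexponential degree growth (\emph{see} \ref{degrees}), and Proposition \ref{higher} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nilp}]
Let $x$ belong to $\gamma_2\N$. By Lemma \ref{dist} {\sl (i)} we have $\log\|x^m\|=O(\sqrt m)$, so $\lambda(x)=1$; this is the argument of \cite{De}. Hence all the elements $x_j$ of Lemma \ref{dist} {\sl (ii)} satisfy $\lambda(x_j)=\lambda(x_j^{-1})=1$. Proposition \ref{first}, applied to the cyclic group $\langle x_j\rangle$, shows that $\|x_j^m\|$ grows at most polynomially in $|m|$. It follows that
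$$\|g\|\leq\|x_1^{m_1}\|\cdots\|x_l^{m_l}\|$$
is bounded by a polynomial in $|g|$. So $\N$ has the second property of Theorem \ref{growth}. The estimate for $h$ follows from $|h^m|=O(m^{1/k})$.
\end{proof}

We first prove a version of Theorem \ref{class} which is valid in any characteristic.

\begin{thm}\label{unip}
Let $\G$ be a group of automorphisms of $X$ or, if $X$ is projective and $\mathbb{Q}$-factorial, of pseudo-automorphisms. Suppose that $\G$ acts on $V(X)$ by unipotent operators. Then its image in $\GL(V(X))$ is nilpotent of class at most $n-1$. If $\G$ fixes a class $M\in\Nef$ with $M^\nu\cdot\omega^{n-\nu}>0$ and $\nu\geq1$, the class is at most $n-\nu$.
\end{thm}

\begin{proof}
Set $\nu=1$ if no class $M$ is given. A bound on the nilpotency class can be checked on finitely generated subgroups, so we may assume that $\G$ is finitely generated. By \textsc{Kolchin}'s theorem its image $\N$ is unitriangular in a suitable basis. Thus $\N$ is nilpotent, and the norm of $g_V^*$ is bounded by a polynomial in $|g|$. By \ref{linear} the group $\G$ has subexponential degree growth, and Proposition \ref{first} gives
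$$\deg_1(g)=O\big(|g|^{2(n-\nu)}\big).$$

Let $h\in\G$ map to a non-trivial element of $\gamma_k\N$. By Lemma \ref{dist}, for each $m\geq1$ there is a word $w_m$ in the generators of $\G$, of length $O(m^{1/k})$, which acts on $V(X)$ as $h^m$ does. Then $w_m$ and $h^m$ have the same first degree. By Lemma \ref{quad}, there is $c>0$ such that for large $m$
$$c\,m^2\leq\deg_1(h^m)=\deg_1(w_m)=O\big(m^{2(n-\nu)/k}\big).$$
Therefore $k\leq n-\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
By the theorem of \textsc{Gromov} and \textsc{Yomdin} \cite{Gr, Yo}, the eigenvalues of an element of $\G$ on the lattice $H=\H^2(X,\Z)/\text{torsion}$ have modulus at most $1$. By \textsc{Kronecker}'s theorem they are roots of unity. Let $\G'$ be the subgroup of finite index which acts trivially on $H/3H$. If $\zeta$ is an eigenvalue of one of its elements, then $(\zeta-1)/3$ is an algebraic integer whose conjugates all have modulus less than $1$. So $\zeta=1$. The image of $\G'$ in $\GL(H)$ is therefore unipotent, and hence is a finitely generated nilpotent group.

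By the theorem of \textsc{Fujiki} and \textsc{Lieberman} \cite{Fu, Li}, the group $\Aut^0(X)$ has finite index in the stabilizer of a K\"ahler class. So the kernel of $\G'/\G_0\to\GL(H)$ is finite. The centralizer of this kernel has finite index and is finitely generated and nilpotent, so it is virtually torsion-free. We obtain a subgroup $\G''\supset\G_0$ of finite index in $\G'$ such that $\G''/\G_0$ is torsion-free. By the same theorem, $\G''/\G_0$ acts faithfully on $\H^{1,1}(X,\R)$. This action is unipotent, so $\G''/\G_0$ has class at most $n-1$ by Theorem \ref{unip}.

Suppose finally that $\kappa=\kappa(X)\geq1$. Choose a pluricanonical map $\phi\colon X\dasharrow\mathbb{P}^N$ whose image has dimension $\kappa$. It is equivariant for a linear action of $\Aut(X)$. On a model where $\phi$ is holomorphic, let $M$ be the pull-back of the hyperplane class. Then $M$ belongs to $\Nef$, is fixed by $\G$, and satisfies $M^\kappa\cdot\omega^{n-\kappa}>0$. By Theorem \ref{unip} the class of $\G''/\G_0$ is at most $n-\kappa$.
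\end{proof}

\begin{rem}
Let $X$ be a complex projective variety with $\mathbb{Q}$-factorial terminal singularities and nef canonical class, for instance a \textsc{Calabi}--\textsc{Yau} manifold. Every birational transformation of $X$ is then a pseudo-automorphism. If all elements of a subgroup $\G$ of $\Bir(X)$ have first dynamical degree $1$, the argument above, applied to the \textsc{N\'eron}--\textsc{Severi} lattice, shows that $\G$ is virtually unipotent on $V(X)$. Its image in $\GL(V(X))$ is therefore virtually nilpotent of class at most $n-1$.
\end{rem}

\begin{egs}
The following examples, of the kind considered in \cite{DLOZ1, DLOZ2}, show that our bounds are attained. Let $E$ be a complex elliptic curve, and $\mathsf{U}_r$ the group of upper unitriangular $r\times r$ integer matrices. All finite index subgroups of $\mathsf{U}_r$ have class $r-1$.

\smallskip

{\it 1.} The group $\mathsf{U}_n$ acts on $X=E^n$ with zero entropy and meets $\Aut^0(X)$ trivially, so the bound $n-1$ is optimal. If $J\in\mathsf{U}_n$ is a full \textsc{Jordan} block, then $\deg_p(J^m)$ is comparable to the square of the norm of $\bigwedge^pJ^m$, that is, to $m^{2p(n-p)}$. So the exponents of Theorem \ref{growth} are optimal for every $p$.

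\smallskip

{\it 2.} Let $1\leq\kappa<n$ and $r=n-\kappa$. Let $Y$ be a manifold of general type and of dimension $\kappa$, with a surjective morphism $\pi\colon Y\to E$. The manifold $X=Y\times E^r$ has \textsc{Kodaira} dimension $\kappa$. The automorphisms
$$(y,z)\mapsto\big(y,\ Uz+\pi(y)v\big),\qquad U\in\mathsf{U}_r,\ v\in\Z^r,$$
form a group isomorphic to $\mathsf{U}_{r+1}$, which acts faithfully and unipotently on the cohomology of $X$. Its class is $n-\kappa$.
\end{egs}

\end{document}
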